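\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{rema}[theo]{Remark}
\newtheorem{Defi}[theo]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\ch}{{\rm ch}}
\newcommand{\Ah}{\widehat{A}}
\newcommand{\Kb}{\overline{K}}

\title{Direct summands of Jacobians and cycles of prime codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a complex abelian variety $A$ is a direct summand in a Jacobian if and only if, for each prime $p$, the class $c_1(\mathcal{P})^p/p$ on $A\times\Ah$ is algebraic modulo $p$, where $\mathcal{P}$ is the Poincar\'e bundle. At a given prime, the curve classes in Voisin's criterion are thus replaced by a single class, whose codimension is independent of $\dim A$ and is the smallest possible. As an application, a smooth cubic threefold has universally trivial ${\rm CH}_0$ if and only if $\theta^2/2$ is algebraic on its intermediate Jacobian.
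\end{abstract}

\section{Introduction}

This paper asks which cycles are needed to make an abelian variety a direct summand in a product of Jacobians. We work over $\mathbb{C}$, except in Section \ref{secfield}, and direct summands are understood without reference to polarizations. Let $A$ be an abelian variety of dimension $g\geq1$ and let
$$\ell:=c_1(\mathcal{P})\in H^2(A\times\Ah,\Z)$$
be the class of the Poincar\'e bundle. The classes $\ell^k/k!$ are integral Hodge classes. Our starting point is the main theorem of Voisin \cite{voisin}, which we state together with the result of Beckmann and de Gaay Fortman \cite[Theorem 1.1]{BdGF} that it complements.

\begin{theo}\label{theoknown} {\rm (\cite{BdGF}, \cite{voisin})} The following are equivalent:

(a) $A$ is a direct summand in a product of Jacobians.

(b) The integral Hodge conjecture holds for curve classes on $A\times\Ah$.

(c) The curve class $\ell^{2g-1}/(2g-1)!$ is algebraic.

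(d) All the classes $\ell^k/k!$ are algebraic.
\end{theo}

Scavia and Suzuki \cite{SS} extended this to arbitrary base fields. Engel, de Gaay Fortman and Schreieder \cite{EGFS} showed that these conditions fail for a very general principally polarized abelian variety of dimension $g\geq 4$. Their obstruction is at the prime $2$, and Engel and Schreieder \cite{ES} found one at each prime $p\leq g/2$.

The criteria of \cite{BdGF}, \cite{voisin}, \cite{SS} all require a cycle of dimension $1$ (or of dimension $2$, in a variant given in \cite{BdGF}). Cycles of small codimension are then obtained from Pontryagin products. Cup-products do not allow one to go back, because the divisibility gets lost: the square of $\ell^2/2$ is $6$ times $\ell^4/4!$. We show nevertheless that, at each prime $p$, everything is decided by the first class whose denominator involves $p$.

\begin{Defi}\label{defi}
Let $p$ be a prime. We say that $A$ is a summand at $p$ if multiplication on $A$ by some integer prime to $p$ factors through a product of Jacobians.

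An integral cohomology class is algebraic at $p$ if its product with some integer prime to $p$ is algebraic. It is algebraic modulo $p$ if its image in cohomology with coefficients in $\Fp$ is the class of a cycle.
\end{Defi}

A class which is algebraic at $p$ is algebraic modulo $p$. Our main result is the following.

\begin{theo}\label{theomain}
Let $A$ be any abelian variety and let $p$ be a prime. The following are equivalent:

(i) $A$ is a summand at $p$.

(ii) All integral Hodge curve classes on $A\times\Ah$ are algebraic at $p$.

(iii) All the classes $\ell^k/k!$ are algebraic at $p$.

(iv) The class $\ell^p/p\in H^{2p}(A\times\Ah,\Z)$ is algebraic modulo $p$.

(v) There exists $\xi\in K_0(A\times\Ah)$ such that $\ch(\xi)\equiv\ell$ modulo $pH^*(A\times\Ah,\Z)$.
\end{theo}

The equivalence of (i), (ii) and (iii) is the local form of Theorem \ref{theoknown}. The new point is that (iv) is sufficient. For example, one cycle of codimension $2$ settles the $2$-primary part of the integral Hodge conjecture for curve classes on $A\times\Ah$, however large $g$ is. Taking all primes together, we get

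\begin{coro}\label{coromain}
An abelian variety $A$ of dimension $g$ is a direct summand in a product of Jacobians if and only if $\ell^p/p$ is algebraic modulo $p$ for each prime $p<2g$. It is then a direct summand in the Jacobian of a smooth connected curve.
\end{coro}

In the presence of a principal polarization, the criterion can be read on $A$ itself.

\begin{theo}\label{theoppav}
Let $(A,\theta)$ be a principally polarized abelian variety of dimension $g$. The minimal class $\gamma_{\rm min}=\theta^{g-1}/(g-1)!$ is algebraic at $p$ if and only if $\theta^p/p$ is algebraic modulo $p$. In this case $A$ is a summand at $p$, and all the classes $\theta^k/k!$ are algebraic at $p$.

In particular, $\gamma_{\rm min}$ is algebraic if and only if $\theta^p/p$ is algebraic for each prime $p<g$.
\end{theo}

On a Prym variety, $2\gamma_{\rm min}$ is the class of the Abel--Prym curve. Hence a Prym variety is a direct summand in a Jacobian exactly when $\theta^2/2$ is algebraic. For cubic threefolds we obtain the following.

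\begin{coro}\label{corocubic}
A smooth cubic threefold has universally trivial ${\rm CH}_0$ if and only if $\theta^2/2$ is algebraic on its intermediate Jacobian. For a very general cubic threefold, this class is not algebraic.
\end{coro}

Our last result says that the codimension in Theorem \ref{theomain}(iv) cannot be lowered, and that no prime can be left out of the criterion.

\begin{prop}\label{propopt}
Let $p$ be a prime.

(i) There is an abelian variety $A$ which is not a summand at $p$, although all integral Hodge classes of degree $<2p$ on $A\times\Ah$ are algebraic at $p$.

(ii) There is an abelian variety which is a summand at every prime except $p$.
\end{prop}

\begin{rema}{\rm
A class of larger codimension need not do either, at least in Theorem \ref{theoppav}. On the intermediate Jacobian of a very general cubic threefold, $\theta^3/3!$ is algebraic \cite{CG}, while $\gamma_{\rm min}$ is not algebraic at $2$ \cite{EGFS}. Note also that Theorem \ref{theomain} determines the primes dividing the least $m>0$ such that $m\,Id_A$ factors through a Jacobian, but not their exponents.}
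\end{rema}

The proof of Theorem \ref{theomain} takes place in $K$-theory and has two models. One is the lemma of Bhatt and Scholze \cite[Lemma 2.35]{BS}: in a $p$-torsion free $\Z_{(p)}$-algebra with a lift of Frobenius, an element which has a $p$-th divided power has all its divided powers. The Adams operation $\psi^p$ is such a lift. The lemma does not apply directly, because a cycle class only prescribes the leading term of a Chern character, and the other terms are Hodge classes about which nothing is known. We remove them by using the Fourier transform to view them as operators. The other model is the Picard bundle on a Jacobian, whose Chern character is linear in $\theta$ and whose Chern classes are, up to sign, the classes $\theta^k/k!$ (see \cite{mattuck}). The element $\xi$ of (v) is a substitute for this bundle.

\section{Curve classes and factorization through a Jacobian}\label{seccurves}

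We prove in this section the equivalence of (i), (ii) and (iii) in Theorem \ref{theomain}. The arguments are variants of those of \cite{BdGF} and \cite{voisin}.

If $Y$ is an abelian variety, we denote by $H^+(Y)$ the sum of the groups $H^{2i}(Y,\Z)$ with $i>0$. For $u\in H^+(Y)$, we write $u^{[k]}:=u^k/k!$. One has
\begin{equation}\label{eqsum}
(u+v)^{[k]}=\sum_{i=0}^k u^{[i]}v^{[k-i]},\qquad (nu)^{[k]}=n^ku^{[k]}.
\end{equation}
As $H^*(Y,\Z)$ is an exterior algebra, $u$ is a sum of commuting integral classes of square zero. Hence $u^{[k]}$ is integral by (\ref{eqsum}). It also follows from (\ref{eqsum}) that
\begin{equation}\label{eqmodp}
(u+pv)^{[k]}\equiv u^{[k]}\pmod p\qquad\text{for } u,v\in H^+(Y).
\end{equation}
Here and below, congruences are taken in the lattice $H^*(Y,\Z)$.

Let $B_1,B_2$ be abelian varieties. The {\it mixed component} of a class $c\in H_2(B_1\times B_2,\Z)$ is its K\"unneth component in
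$$H_1(B_1,\Z)\otimes H_1(B_2,\Z)={\rm Hom}(H_1(\widehat{B}_2,\Z),H_1(B_1,\Z)).$$
It is equal to $c-(Id\times 0)_*c-(0\times Id)_*c$, so it is algebraic if $c$ is. The Hodge classes in this group correspond bijectively to the homomorphisms $\phi:\widehat{B}_2\rightarrow B_1$, and we denote them by $[\phi]$. If $(f_1,f_2):C\rightarrow B_1\times B_2$ is a morphism from a smooth projective curve, the mixed component of $(f_1,f_2)_*[C]$ is the class of
\begin{equation}\label{eqcurve}
\widehat{B}_2\stackrel{f_2^*}{\longrightarrow}J(C)\stackrel{f_{1*}}{\longrightarrow}B_1,
\end{equation}
up to a universal sign which we absorb in the notation $[\phi]$. Indeed, the mixed component of the diagonal of $C$ is given by Poincar\'e duality.

\begin{prop}\label{propfactor}
For a homomorphism $\phi:\widehat{B}_2\rightarrow B_1$, the following are equivalent:

(a) The class $[\phi]$ is algebraic.

(b) $\phi$ factors through the Jacobian of a smooth connected curve.

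(c) $\phi$ factors through a product of Jacobians.
\end{prop}

\begin{proof}
Clearly (b) implies (c). Under (c), $\phi$ is a sum of composites $\widehat{B}_2\rightarrow J(C)\rightarrow B_1$. By the Albanese property and the autoduality of $J(C)$, each of them has the form (\ref{eqcurve}). This gives (a).

Assume (a), and write $[\phi]=\sum_i n_i(f_{1,i},f_{2,i})_*[C_i]$, where the $C_i$ are smooth projective curves. Let $Z$ be their disjoint union, mapped to $B_1\times B_2$ by $(-n_if_{1,i},f_{2,i})$ on $C_i$. The mixed component of its class is $-[\phi]$. Using an embedding of $Z$ in $\mathbb{P}^3$, we lift this map to an embedding of $Z$ in $W:=B_1\times B_2\times\mathbb{P}^3$. Let $d=\dim W$, and let $\tau:\widetilde{W}\rightarrow W$ be the blow-up of $Z$, with exceptional divisor $E$. We choose a sum $h$ of pull-backs of ample divisors on the three factors such that $\tau^*h-E$ is very ample. By Bertini's theorem, $d-1$ general members of this linear system cut out a smooth connected curve $C$, and
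$$\tau_*[C]=\tau_*(\tau^*h-E)^{d-1}=h^{d-1}-[Z].$$
The class $h^{d-1}$ is invariant under $-Id_{B_1}$, so its image in $H_2(B_1\times B_2,\Z)$ has no mixed component. The mixed component of the image of $[C]$ is therefore $[\phi]$, and (\ref{eqcurve}) gives (b).
\end{proof}

In dual bases of $H^1(A,\Z)$ and $H^1(\Ah,\Z)$ we have $\ell=\sum_{i=1}^{2g}e_i\wedge e_i^*$. Thus $\ell^{[k]}\in H^k(A,\Z)\otimes H^k(\Ah,\Z)$, and, taking $B_1=A$ and $B_2=\Ah$,
\begin{equation}\label{eqid}
\ell^{[2g-1]}=\sum_{i}\prod_{j\neq i}(e_j\wedge e_j^*)=\pm[Id_A]\quad\text{in } H_2(A\times\Ah,\Z).
\end{equation}
Recall also from \cite{beauville}, \cite{mukai} that the correspondence $e^\ell=\ch(\mathcal{P})$ induces the Fourier transform $F$. For each $k$, it is an isomorphism of integral Hodge structures, up to a Tate twist,
$$F:H^{2g-k}(A,\Z)\cong H^k(\Ah,\Z).$$
Its inverse is induced by the transpose of $(-1)^g\ch(\mathcal{P}^{-1})$.

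\begin{proof}[Proof of the equivalence of (i), (ii) and (iii) in Theorem \ref{theomain}]
Assume (i). Let $j:A\rightarrow J$ and $\pi:J\rightarrow A$ satisfy $\pi\circ j=m\,Id_A$, where $J$ is a product of Jacobians and $p\nmid m$. By Poincar\'e's formula and (\ref{eqsum}), the product polarization $\theta$ of $J$ has algebraic divided powers. So does the Poincar\'e class
\begin{equation}\label{eqpoinc}
\ell_J=s^*\theta-{\rm pr}_1^*\theta-{\rm pr}_2^*\theta
\end{equation}
on $J\times\widehat{J}\cong J\times J$, where $s$ is the sum map. As $(j\times\widehat{\pi})^*\ell_J=m\ell$, the classes $m^k\ell^{[k]}$ are algebraic. This proves (iii).

Assume (iii), and let $X=A\times\Ah$. The Poincar\'e class of $\widehat{X}$ is a sum of two pull-backs of $\ell$, so its divided powers are algebraic at $p$. Any integral Hodge curve class on $X$ is the Fourier transform of an integral Hodge class of degree $2$ on $\widehat{X}$, that is, of a divisor class. This proves (ii).

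Finally, (ii) says in particular that $[m\,Id_A]$ is algebraic for some $m$ prime to $p$. This gives (i) by Proposition \ref{propfactor}.
\end{proof}

\section{Chern characters and divided powers}\label{secK}

As $\ell^p/p=(p-1)!\,\ell^{[p]}$, condition (iii) of Theorem \ref{theomain} implies (iv). We now prove that (iv) implies (v) and that (v) implies (i).

For an abelian variety $Y$, let $K(Y)$ be the image of the Chern character $\ch:K_0(Y)\rightarrow H^*(Y,\mathbb{Q})$, where $K_0(Y)$ is the Grothendieck ring of algebraic vector bundles. We use the following standard facts.

\begin{enumerate}
\item[(K1)] $K(Y)$ is a subring of $H^{\rm even}(Y,\Z)$. Indeed, $Y$ is homeomorphic to a product of circles, so by the K\"unneth formula the Chern character identifies its topological $K$-theory with its integral cohomology.
\item[(K2)] These subrings are stable under pull-back and push-forward by homomorphisms of abelian varieties. For push-forward this is the Grothendieck--Riemann--Roch theorem, the Todd classes being trivial.
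\item[(K3)] Any algebraic class $z\in H^{2k}(Y,\Z)$ differs from an element of $K(Y)$ by terms of degree $>2k$. For the class of a subvariety $Z$, one takes $\ch(\mathcal{O}_Z)$.
\item[(K4)] Let $\psi^p$ be multiplication by $p^k$ on $H^{2k}(Y,\Z)$. Then $u^p-\psi^p(u)\in pK(Y)$ for all $u\in K(Y)$.
\end{enumerate}

In (K4), $\psi^p$ corresponds to the Adams operation on $K_0(Y)$. For the class of a vector bundle, (K4) holds because $(\sum t_i)^p-\sum t_i^p$ is $p$ times an integral polynomial in the elementary symmetric functions of the $t_i$. The general case follows since $u\mapsto u^p-\psi^p(u)$ is additive modulo $pK(Y)$.

We denote by $\Kb(Y)$ the image of $K(Y)$ in $H^*(Y,\Fp)$. Condition (v) says that $\ell\in\Kb(A\times\Ah)$.

\subsection{From a cycle of codimension $p$ to a virtual bundle}

\begin{prop}\label{propkey}
If $\ell^p/p$ is algebraic modulo $p$, then $\ell\in\Kb(A\times\Ah)$.
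\end{prop}

The first step is to realize all the divided powers of $\ell$ as leading terms.

\begin{lemm}\label{leleading}
Assume that $\ell^p/p$ is algebraic modulo $p$. Then for each $k\geq0$ there exists $u_k\in\Kb(A\times\Ah)$ such that
\begin{equation}\label{eqleading}
u_k=\ell^{[k]}+(\text{terms of degree}>2k)\quad\text{in } H^*(A\times\Ah,\Fp).
\end{equation}
\end{lemm}

We first explain how the proposition follows.

\begin{proof}[Proof of Proposition \ref{propkey}]
For abelian varieties $B,B'$, we identify a class $\alpha\in H^{\rm even}(B\times B',\Fp)$ with the linear map
$$H^*(B,\Fp)\rightarrow H^*(B',\Fp),\qquad x\mapsto{\rm pr}_{2*}({\rm pr}_1^*x\cup\alpha).$$
This map determines $\alpha$, by the K\"unneth formula and Poincar\'e duality. The component of $\alpha$ in $H^a(B)\otimes H^b(B')$ corresponds to the block $H^{2\dim B-a}(B)\rightarrow H^b(B')$. By (K1) and (K2), a composite of correspondences belonging to $\Kb$ again belongs to $\Kb$. Both $F$ and $F^{-1}$ are of this kind. Hence
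$$R:=\Kb(\Ah\times\Ah)$$
is a subalgebra of ${\rm End}\,H^*(\Ah,\Fp)$, and it contains $Id=F\circ F^{-1}$.

Let $\pi_k$ be the projector of $H^*(\Ah,\Fp)$ onto $H^k(\Ah,\Fp)$. Since $\ell^{[k]}$ is the only component of $e^\ell$ of degree $k$ on $\Ah$, we have
\begin{equation}\label{eqpik}
\ell^{[k]}=\pi_k\circ F.
\end{equation}
Furthermore $F^{-1}$ maps $H^a(\Ah)$ to $H^{2g-a}(A)$. The component of $u_k$ in $H^a(A)\otimes H^b(\Ah)$ therefore gives the block $H^a(\Ah)\rightarrow H^b(\Ah)$ of $u_k\circ F^{-1}$. From (\ref{eqleading}) and (\ref{eqpik}) we get
\begin{equation}\label{eqtriang}
u_k\circ F^{-1}=\pi_k+w_k\in R,\qquad\text{with } \pi_b\circ w_k\circ\pi_a=0\text{ if }a+b\leq 2k.
\end{equation}

We claim that $\pi_k\in R$ for all $k$, and prove it by decreasing induction, starting from $\pi_k=0$ for $k>2g$. Assume that $\pi_j\in R$ for all $j>k$. Then
$$\epsilon:=\sum_{j\leq k}\pi_j=Id-\sum_{j>k}\pi_j$$
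belongs to $R$. By (\ref{eqtriang}), $\epsilon\circ w_k\circ\epsilon=0$, so that
$$\pi_k=\epsilon\circ(\pi_k+w_k)\circ\epsilon\in R.$$
This proves the claim. In particular $\pi_1\in R$, and by (\ref{eqpik}) the class $\ell=\pi_1\circ F$ belongs to $\Kb(A\times\Ah)$.
\end{proof}

Lemma \ref{leleading} rests on the following general fact.

\begin{lemm}\label{ledp}
Let $Y$ be an abelian variety and let $u\in K(Y)$ have no component in degrees $0$ and $2$. Then for each $j\geq 0$, the reduction of $u^{[j]}$ modulo $p$ belongs to $\Kb(Y)$.
\end{lemm}

\begin{proof}
Let $I\subset K(Y)$ be the ideal of elements with no component in degrees $0$ and $2$. By (K4), the formula
$$\delta(v):=\frac{v^p-\psi^p(v)}{p}$$
defines a map from $I$ to $I$. For $v\in I$, the class $\psi^p(v)$ is divisible by $p^2$ in $H^*(Y,\Z)$, because the components of $v$ are integral by (K1) and have degree at least $4$. Hence
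\begin{equation}\label{eqdelta}
\delta(v)\equiv(p-1)!\,v^{[p]}\pmod p.
\end{equation}
Next, we have
$$(u^{[p^i]})^{[p]}=\frac{(p^{i+1})!}{p!\,((p^i)!)^p}\,u^{[p^{i+1}]},$$
and the coefficient is an integer prime to $p$, by Legendre's formula. Using (\ref{eqdelta}) and (\ref{eqmodp}), we find by induction on $i$ that the iterates of $\delta$ satisfy
$$\delta^i(u)\equiv c_i\,u^{[p^i]}\pmod p,$$
with $c_i$ prime to $p$. Now write $j=\sum_ij_ip^i$ with $0\leq j_i<p$. The element $\prod_i\delta^i(u)^{j_i}$ of $K(Y)$ is congruent modulo $p$ to
$$\Big(\prod_ic_i^{j_i}\Big)\frac{j!}{\prod_i((p^i)!)^{j_i}}\,u^{[j]}.$$
This coefficient is again prime to $p$, by Legendre's formula.
\end{proof}

\begin{proof}[Proof of Lemma \ref{leleading}]
As $(p-1)!$ is prime to $p$, there is an algebraic class $z$ of degree $2p$ with $z\equiv\ell^{[p]}$ modulo $p$. By (K3), there is $u\in K(A\times\Ah)$ which differs from $z$ by terms of degree $>2p$. Lemma \ref{ledp} applies to $u$, since $2p\geq4$. Write $k=pj+i$ with $0\leq i<p$. As $e^\ell-1=\ch(\mathcal{P})-1$ belongs to $K(A\times\Ah)$, the reduction of $(e^\ell-1)^i\,u^{[j]}$ belongs to $\Kb(A\times\Ah)$. This class has no term of degree $<2k$. By (\ref{eqmodp}), its term of degree $2k$ is
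$$\ell^i\,z^{[j]}\equiv\ell^i\,(\ell^{[p]})^{[j]}=\frac{k!}{j!\,(p!)^j}\,\ell^{[k]}\pmod p.$$
The coefficient is prime to $p$, because $v_p(k!)=j+v_p(j!)$. Dividing by it in $\Fp$, we obtain $u_k$.
\end{proof}

\subsection{From a virtual bundle to a curve}

\begin{proof}[End of the proof of Theorem \ref{theomain}]
By Proposition \ref{propkey}, (iv) implies (v). Assume (v), and write $\ch(\xi)=\ell+pw$ with $w$ integral. By Newton's identities, the total Chern class of $\xi$ is
$$c(\xi)=\exp\Big(\sum_{k\geq1}(-1)^{k-1}(k-1)!\,\ch_k(\xi)\Big)=\exp(\ell+pw'),$$
where $w'\in H^+(A\times\Ah)$. This equality holds in integral cohomology, as there is no torsion. By (\ref{eqmodp}), $c(\xi)\equiv e^\ell$ modulo $p$. Using (\ref{eqid}), we get
\begin{equation}\label{eqchern}
c_{2g-1}(\xi)\equiv\pm[Id_A]\pmod p.
\end{equation}
The left hand side is the class of a $1$-cycle with integral coefficients. Its mixed component is thus an algebraic class $[\phi]$, with $\phi\in{\rm End}(A)$, and $\phi$ factors through a Jacobian by Proposition \ref{propfactor}. By (\ref{eqchern}), $\phi$ acts as $\pm Id$ on $H_1(A,\Fp)$. It is therefore an isogeny, of degree $d$ prime to $p$. There exists $\phi'\in{\rm End}(A)$ with $\phi'\circ\phi=d\,Id_A$, so $d\,Id_A$ factors through a Jacobian. This is (i).
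\end{proof}

\begin{proof}[Proof of Corollary \ref{coromain}]
The condition is necessary by Theorem \ref{theomain}. Assume that it holds. For $p\geq 2g$, the class $\ell^p/p$ is zero or a multiple of the class of a point, so it is algebraic. By Theorem \ref{theomain}, $A$ is thus a summand at every prime. The integers $m$ such that $m\,Id_A$ factors through a product of Jacobians form an ideal of $\Z$, and this ideal is contained in no maximal ideal. Hence it contains $1$. By Proposition \ref{propfactor}, $Id_A$ then factors through the Jacobian of a smooth connected curve.
\end{proof}

\section{Applications and complements}

\subsection{Minimal classes and cubic threefolds}

\begin{proof}[Proof of Theorem \ref{theoppav}]
We identify $\Ah$ with $A$, so that $\ell=s^*\theta-{\rm pr}_1^*\theta-{\rm pr}_2^*\theta$ as in (\ref{eqpoinc}). The multinomial formula gives
$$\frac{\ell^p}{p}=s^*\frac{\theta^p}{p}+(-1)^p\,{\rm pr}_1^*\frac{\theta^p}{p}+(-1)^p\,{\rm pr}_2^*\frac{\theta^p}{p}+Q,$$
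where $Q$ is an integral polynomial in divisor classes. If $\theta^p/p$ is algebraic modulo $p$, then so is $\ell^p/p$. By Theorem \ref{theomain}, $A$ is then a summand at $p$ and the Hodge curve classes on $A\times\Ah$ are algebraic at $p$. Projecting to $A$, we see that $\gamma_{\rm min}$ is algebraic at $p$.

For the converse we argue as in \cite{BdGF}. Assume that $m\gamma_{\rm min}=\sum_in_if_{i*}[C_i]$, where $p\nmid m$ and the $f_i:C_i\rightarrow A$ are morphisms from smooth projective curves. The Pontryagin divided power $(f_{i*}[C_i])^{*j}/j!$ is algebraic, being the push-forward of the fundamental class of the symmetric product $C_i^{(j)}$. Formulas (\ref{eqsum}) also hold for the Pontryagin product, so
$$\frac{(m\gamma_{\rm min})^{*j}}{j!}=m^j\,\theta^{[g-j]}$$
is algebraic for $0\leq j\leq g$. (The equality is checked in a symplectic basis.) Thus all the $\theta^{[k]}$ are algebraic at $p$, and so is $\theta^p/p$.

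The last assertion follows, since a class is algebraic if and only if it is algebraic at every prime, and $\theta^p/p$ is always algebraic when $p\geq g$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corocubic}]
The intermediate Jacobian $(J,\theta)$ of a smooth cubic threefold has dimension $5$. By \cite[Theorem 1.7]{voisinjems}, the cubic has universally trivial ${\rm CH}_0$ if and only if $\theta^4/4!$ is algebraic on $J$. By Theorem \ref{theoppav}, this means that $\theta^2/2$ and $\theta^3/3$ are algebraic. The second class always is, because $\theta^3/3!$ is the class of the Fano surface of lines \cite{CG}. This proves the first statement. The second follows, as $\theta^4/4!$ is not algebraic for a very general cubic threefold by \cite[Theorem 1.3]{EGFS}.
\end{proof}

\subsection{Optimality of the criterion}

\begin{proof}[Proof of Proposition \ref{propopt}]
(i) Let $(A,\theta)$ be a very general principally polarized abelian variety of dimension $g\geq2p$. By \cite[Theorem 1.1]{ES}, the class of any curve in $A$ is a multiple of $p\gamma_{\rm min}$. So condition (ii) of Theorem \ref{theomain} fails, and $A$ is not a summand at $p$.

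The Hodge group of $A$ is ${\rm Sp}(2g)$. By the invariant theory of this group, the algebra of rational Hodge classes on $A\times\Ah\cong A\times A$ is generated by
$$\theta_1=\sum_i x_iy_i,\qquad \ell=\sum_i(x_iy_i'+x_i'y_i),\qquad\theta_2=\sum_ix_i'y_i',$$
where $x_i,y_i$ and $x_i',y_i'$ are two copies of a symplectic basis of $H^1(A,\Z)$. Let
$$\alpha=\sum_{a+b+c=k}\lambda_{abc}\,\theta_1^a\,\ell^b\,\theta_2^c,\qquad\lambda_{abc}\in\mathbb{Q},$$
be an integral Hodge class, with $k<p$. The coefficient in $\alpha$ of the monomial
$$\prod_{i\leq a}x_iy_i\prod_{a<i\leq a+b}x_iy_i'\prod_{a+b<i\leq k}x_i'y_i'$$
is $a!\,b!\,c!\,\lambda_{abc}$, and it is an integer. Hence $k!\,\alpha$ is an integral polynomial in divisor classes, and $\alpha$ is algebraic at $p$.

(ii) Let $A$ be as in (i). It is a quotient of a Jacobian $J$, so there exist an abelian variety $B$ and an isogeny $A\times B\rightarrow J$. We factor it as
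$$A\times B\rightarrow A'\rightarrow J,$$
where the first isogeny has degree prime to $p$ and the degree of the second is a power of $p$. It is immediate from Definition \ref{defi} that being a summand at a prime $q$ passes to direct factors and is invariant under isogenies of degree prime to $q$. Thus $A'$ is a summand at every $q\neq p$. It is not a summand at $p$, since $A$ is not.
\end{proof}

\subsection{Non-closed base fields}\label{secfield}

The same proof sharpens the theorem of Scavia and Suzuki in characteristic $0$.

\begin{coro}
Let $A$ be an abelian variety of dimension $g$ over a subfield $k$ of $\mathbb{C}$. Then $A$ is a direct summand, over $k$, in a product of Jacobians of curves with a $k$-point if and only if, for each prime $p<2g$, the class $\ell^p/p$ is congruent modulo $p$ to the class of a cycle defined over $k$.
\end{coro}

\begin{proof}
We use two statements from \cite[Theorem 1.2]{SS} and the comments following it. First, if $A$ is such a direct summand, then for each $p$ the class $\ch(\mathcal{P})$ is a $\Z_p$-linear combination of classes of cycles defined over $k$. This gives the necessity. Second, if $\ell^{[2g-1]}$ is the class of a cycle defined over $k$, then $A\times\Ah$, hence also $A$, is such a direct summand.

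Assume that the congruences hold for $p<2g$. They hold trivially for $p\geq2g$. Facts (K1)--(K4) remain true if we only allow abelian varieties, homomorphisms, bundles and cycles defined over $k$, and $\mathcal{P}$ is defined over $k$. For each $p$, Section \ref{secK} thus produces a $1$-cycle over $k$ of class $[\phi]$, where $\phi$ is an isogeny of degree $d$ prime to $p$. The \'etale class of this cycle is Galois invariant, so $\phi$ and $\phi'=d\,\phi^{-1}$ are defined over $k$. Pushing forward by $\phi'\times Id_{\Ah}$, we get a $1$-cycle over $k$ of class $d\,[Id_A]$. As $p$ varies, these integers $d$ generate $\Z$. By (\ref{eqid}), $\ell^{[2g-1]}$ is therefore the class of a cycle defined over $k$.
\end{proof}

\end{document}
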